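\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\sT{\mathcal{T}}
\def\Area{\operatorname{Area}}

\title[Cubic complexity in right triangles]{Billiards in every right triangle\\ have at least cubic complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every right triangle has at least $\kappa T^2/\Area$ generalized diagonals of length at most $T$, for an absolute constant $\kappa>0$ and all large $T$. Its billiard complexity is therefore at least cubic. These are the orders of growth of a rational polygon, but we assume nothing about the angles. We also treat isosceles triangles and parallelograms, and obtain a quadratic lower bound for periodic paths counted with their repetitions. The proofs rest on a counting estimate for hyperelliptic translation surfaces whose constants do not depend on the genus.
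\end{abstract}

\maketitle

A generalized diagonal in a polygon is a billiard path which joins two vertices. When all angles are rational multiples of $\pi$, Masur showed that the number of generalized diagonals of length at most $T$ has order $T^2$. His arguments take place on a compact translation surface. When an angle is irrational this surface has infinite genus, and the arguments no longer apply. Does the quadratic lower bound survive? We prove that it does for every right triangle.

Our construction resembles Hooper's family of surfaces $S_c$, each made from two polygons inscribed in conics \cite{H14}. The conics are ellipses for $|c|<1$, parabolas for $c=1$, and hyperbolas for $c>1$. Hooper views $S_1$ as a limit of compact surfaces, continues the family past $c=1$, and controls the saddle connections by means of convex quadrilaterals. A right triangle unfolds to a surface of the same kind with $|c|<1$. We use a comparison of widths as a local test for a periodic path. Wherever the test fails, the surface must spread out as it does for $c\geq 1$, and we show that this cannot happen too often.

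Our main conclusions are these:
\begin{itemize}
\item Right triangles, isosceles triangles, parallelograms, and polygons with at most two angles other than $\pi/2$ have at least quadratically many generalized diagonals. (See Theorem \ref{thm:diagonals}.)
\item The convex ones have at least cubic complexity. (See Corollary \ref{cor:complexity}.)
\item In the same polygons, periodic paths counted with repetitions grow at least quadratically. Without repetitions, the bound holds on at least a third of the dyadic scales. (See Theorem \ref{thm:bands} and Corollary \ref{cor:bands}.)
\item On the hyperelliptic components of strata, the corresponding bounds hold with absolute constants and the optimal dependence on the genus. (See Theorem \ref{thm:uniform}.)
\end{itemize}

Section \ref{sect:context} discusses earlier work. In section \ref{sect:surfaces} we build compact surfaces which approximate the unfolding of a polygon. Section \ref{sect:background} fixes terminology, and section \ref{sect:results} states the results. The last four sections contain the proofs.

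\section{Context and open problems}
\label{sect:context}

Let $N_P(T)$ be the number of generalized diagonals of length at most $T$ in a polygon $P$. Let $f_P(T)$ be the number of bands of parallel periodic paths of length at most $T$. The {\em complexity} $p_P(m)$ is the number of words of length $m$ which occur as the sequence of sides hit by a billiard path.

For rational $P$, both $N_P(T)$ and $f_P(T)$ lie between positive multiples of $T^2$ for large $T$ \cite{M88,M90}. Cassaigne, Hubert and Troubetzkoy deduced that a convex rational polygon has cubic complexity \cite{CHT}. Vorobets made Masur's bounds effective \cite{Vo}, but his constants deteriorate superexponentially with the genus. They give nothing when an irrational polygon is approximated by rational ones.

For an arbitrary polygon, Katok proved that these functions grow subexponentially \cite{Ka}, and Troubetzkoy proved a quadratic lower bound for the complexity \cite{T98}. Scheglov improved the lower bound for Lebesgue almost every right triangle \cite{Sch}. Right triangles have long been known to contain many periodic paths \cite{CHK,T05}, and Hooper found irrational polygons in which the number of periodic paths exceeds $T\log^k T$ \cite{H07}. Recent preprints give a periodic path in every polygon \cite{Fo}, and ergodicity and weak mixing in every irrational triangle \cite{OAI}. These results do not supply growth rates. Gutkin's survey asks for efficient counting bounds in irrational polygons, and for efficient estimates of the quadratic constants in rational ones \cite[Problems 11 and 12]{Gut}. We know of no published proof of a quadratic lower bound for $N_P$, or of a cubic one for $p_P$, in any irrational polygon.

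Several of our tools come from elsewhere. Flips in empty rectangles are those of veering triangulations \cite{Ag,Gue}. Trees underlie the diagonal changes on hyperelliptic surfaces studied in \cite{FZ,DU}. Lemma \ref{lem:isolated} is a simple non-divergence estimate in the spirit of \cite{MW}. We also use Minkowski's packing argument and the familiar device of twisting a segment in a cylinder. The new ingredient is the inequality of Lemma \ref{lem:tree}, together with a way to apply it which loses nothing as the genus grows.

Two questions remain open. We do not prove that $f_P(T)\geq \kappa T^2/\Area(P)$ for {\em every} large $T$ when repetitions are excluded. Our method also needs a half-turn symmetry, so it does not apply to a general triangle.

\section{The approximating surfaces}
\label{sect:surfaces}

A {\em folded sphere} is a flat cone sphere $Y$ with two marked points $A$ and $B$ of arbitrary angle, $k\geq 1$ further cone points of angle $\pi$, and no other cone points. We call the $k$ points {\em poles}.

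Call a polygon $P$ {\em admissible} if it is a simple polygon with at most two angles other than $\pi/2$, an isosceles triangle, or a parallelogram. Let $DP$ be the sphere made by gluing two copies of $P$ along their boundaries. In the first case, $Y=DP$ is a folded sphere. In the other cases we take $Y=DP/\rho$ for an isometric involution $\rho$. For an isosceles triangle, $\rho$ reflects in the axis and exchanges the two copies, and the midpoint of the base gives the pole. For a parallelogram, $\rho$ rotates each copy by $\pi$, and the two centers give the poles. In all cases the vertices of $P$ map to $A$, $B$ or poles, and every preimage of $A$ or $B$ is a vertex.

Fix a folded sphere $Y$ and an integer $K\geq 2$. A shortest path from $A$ to $B$ is a simple segment, and it avoids the poles because their angles are less than $2\pi$. Cutting along it gives a disk with two sides. Glue $K$ copies of this disk in a chain, matching the sides as they were matched in $Y$. Then fold each of the two free sides onto itself at its midpoint. The result is a flat sphere with $kK+2$ points of angle $\pi$, and one further marked point at which $A$ and $B$ have been identified. By Gauss--Bonnet, its angle is $kK\pi$.

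Let $X_K$ be the orientation double cover of this sphere. It is a translation surface of area $2K\Area(Y)$, and the deck involution has derivative $-I$. Write $\Sigma$ for the preimage of the last marked point, and $W$ for the preimage of the other $kK+2$ points.

Suppose for instance that $P$ is a right triangle with angle $\beta$ at $B$. Then $X_K$ is made from a fan of $K$ isosceles triangles about $B$ and the image of this fan under a half-turn. The outer vertices of the fan are consecutive points in an orbit of the rotation by $2\beta$. Up to an affine map, this is the orbit which Hooper uses for the parameter $c=\cos 2\beta$, although here it need not close up.

\begin{proposition}[Bounded shapes]
\label{prop:shapes}
Each $X_K$ has a geodesic triangulation with vertex set $\Sigma\cup W$ whose triangles belong to a finite list of isometry types depending only on $Y$.
\end{proposition}
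\begin{proof}
Triangulate the cut disk with $A$, $B$ and the poles as vertices. Copy this triangulation along the chain, bisect the two triangles which border the free sides, and lift.
\end{proof}

\section{Background on hyperelliptic surfaces}
\label{sect:background}

In this paper, a {\em hyperelliptic surface} is a closed translation surface $X$ with an involution $\iota$ of derivative $-I$ such that $X/\iota$ is a sphere, together with one $\iota$-orbit $\Sigma$ which contains all cone points. Points of $\Sigma$ are called {\em singular}, and a {\em saddle connection} is a segment which meets $\Sigma$ exactly in its endpoints. Let $W$ be the set of non-singular fixed points of $\iota$, and put $n=\#W$. We always assume that $n\geq4$.

The surfaces $X_K$ are examples. So are all surfaces in $\mathcal H^{\mathit{hyp}}(2g-2)$ and $\mathcal H^{\mathit{hyp}}(g-1,g-1)$, for which $n=2g+1$ and $n=2g+2$ respectively. By Gauss--Bonnet on $X/\iota$, the total angle at $\Sigma$ is $2(n-2)\pi$. So a triangulation by saddle connections has $2(n-2)$ triangles and $3(n-2)$ edges.

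Consider an oriented segment which starts in $W$ and has no point of $\Sigma\cup W$ in its interior. We call it a {\em link} if it ends in $W$, and a {\em spoke} if it ends in $\Sigma$. A link and its image under $\iota$ form a closed geodesic, while a spoke and its image form a saddle connection. We use the same words on a folded sphere, with the poles in place of $W$ and $\{A,B\}$ in place of $\Sigma$. Length is denoted by $\ell$.

A segment with holonomy $(x,y)$ has {\em width} $|x|$ and {\em height} $|y|$. An {\em empty rectangle} is a continuous map to $X$ from a closed rectangle with horizontal and vertical sides, whose restriction to the interior is locally a translation and avoids $\Sigma$. It need not be injective. A triangle in $X$ is {\em boxed} if it extends to an empty rectangle defined on its bounding box.

Call $X$ {\em generic} if it has no horizontal or vertical saddle connection. We use two known facts about generic surfaces.
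\begin{enumerate}
\item[(A)] Empty rectangles of a given width have bounded height, and those of a given height have bounded width. This is a standard consequence of the minimality of the horizontal and vertical flows \cite{Ke}.
\item[(B)] Joining the singular points on the boundary of each maximal empty square decomposes $X$ into triangles and quadrilaterals. A quadrilateral has one vertex on each side of its square. This is \cite[Proposition 2.1]{Gue}. It is stated there for a pseudo-Anosov surface, but the proof uses only genericity.
\end{enumerate}

Finally, a periodic billiard path with an even number of reflections lies in a maximal {\em band} of parallel periodic paths. The length of a band is the least length after which its paths close up with an even number of reflections.

\section{Results}
\label{sect:results}

There is an absolute constant $\kappa>0$ for which the next two theorems hold.

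\begin{theorem}[Generalized diagonals]
\label{thm:diagonals}
If $P$ is admissible, then for all sufficiently large $T$,
$$N_P(T)\geq \frac{\kappa T^2}{\Area(P)}.$$
\end{theorem}

\begin{corollary}[Cubic complexity]
\label{cor:complexity}
If $P$ is convex and admissible, then $\liminf_{m\to\infty} p_P(m)/m^3>0$. In particular, this holds for every right triangle.
\end{corollary}

The rational examples show that neither exponent can be increased.

\begin{theorem}[Periodic bands]
\label{thm:bands}
If $P$ is admissible, then for all sufficiently large $T$,
$$\sum_{\ell(\mathcal B)\leq T}\frac1{\ell(\mathcal B)}\geq \frac{\kappa T}{\Area(P)},$$
where $\mathcal B$ ranges over the bands in $P$.
\end{theorem}

\begin{corollary}[Counting periodic paths]
\label{cor:bands}
Let $P$ be admissible.
\begin{enumerate}
\item For large $T$, there are at least $\kappa T^2/(2\Area(P))$ pairs consisting of a band $\mathcal B$ and an integer $j\geq1$ with $j\ell(\mathcal B)\leq T$.
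\item The set of integers $j\geq 1$ with $f_P(2^j)\geq \kappa\, 4^j/(20\Area(P))$ has lower density at least $1/3$.
\end{enumerate}
\end{corollary}

All of this is deduced from a statement about compact surfaces. For a hyperelliptic surface $X$, let $a=\Area(X)/n$. Let $s$ be the least length of a link or spoke, and let $D$ be the largest distance from a point of $W$ to $\Sigma$.

\begin{theorem}[Uniform counting]
\label{thm:uniform}
Let $X$ be a hyperelliptic surface.
\begin{enumerate}
\item If $T\geq 2^{47}a/s$, then the sum of $1/\ell(\gamma)$ over all links $\gamma$ of length at most $T$ is at least $2^{-66}\,nT/a$.
\item If $T\geq\max(2^{50}a/s,\,2D)$, then there are at least $2^{-73}\,nT^2/a$ spokes of length at most $T$.
\end{enumerate}
\end{theorem}

Thus a surface of genus $g$ in a hyperelliptic component has at least an absolute constant times $g^2T^2/\Area(X)$ saddle connections of length at most $T$, for large $T$. The dependence on $g$ is optimal. Indeed, if $Y$ comes from the isosceles right triangle, then $a$ stays bounded on the surfaces $X_K$ and the holonomies of all spokes lie in a fixed lattice. So there are $O(nT^2)$ spokes of length at most $T$.

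\section{Narrow triangulations}
\label{sect:narrow}

Let $\sT$ be an $\iota$-invariant triangulation of $X$ by saddle connections. No triangle is preserved by a half-turn, so each $p\in W$ is the midpoint of an edge $\sigma_p$. These are exactly the $\iota$-invariant edges, and we call them {\em folds}. The two triangles adjacent to $\sigma_p$ are exchanged by $\iota$. They form a parallelogram $\Pi_p$ centered at $p$, with $\sigma_p$ as a diagonal.

Let $g_p$ be the smaller of the widths of the two diagonals of $\Pi_p$. If the sides of $\Pi_p$ have widths $w$ and $w'$, then the diagonals have widths $w+w'$ and $|w-w'|$. Therefore
\begin{equation}
\label{eq:gap}
g_p=|w-w'|.
\end{equation}

\begin{lemma}[Narrow triangulations]
\label{lem:narrow}
Let $X$ be generic and $\eta>0$. There is an $\iota$-invariant triangulation by saddle connections of width at most $\eta$ such that the following hold for every $p\in W$.
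\begin{enumerate}
\item There is an empty rectangle centered at $p$, of width greater than $\eta$, with the endpoints of $\sigma_p$ on its top and bottom sides.
\item If $\sigma_p$ is the wider diagonal of $\Pi_p$, then there is an empty rectangle centered at $p$, of the same width as $\sigma_p$, with the endpoints of the other diagonal on its top and bottom sides.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (B) after a diagonal linear map, so that squares are replaced by rectangles whose ratio of width to height is $\lambda$. Divide each quadrilateral by the diagonal from its left vertex to its right vertex. This gives an $\iota$-invariant triangulation by boxed triangles. By (A), the heights of its edges tend to zero as $\lambda\to\infty$. There are only finitely many saddle connections of bounded length, and none is horizontal. So for large $\lambda$, every edge has width greater than $\eta$.

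We now describe a flip. Suppose an edge $e$ is the widest edge of both adjacent triangles, and that these triangles are boxed. Develop them into the plane. The third vertex $U$ of the upper triangle lies horizontally between the endpoints of $e$. It cannot be in the interior of an empty rectangle, so it lies on the top side of the bounding box of its triangle. Similarly, the third vertex $V$ of the lower triangle lies on the bottom side of its box. The two boxes have the same horizontal range and overlap in the bounding box of $e$. Their union is therefore an empty rectangle $R$ with the same width as $e$, having $U$ on top and $V$ on the bottom.

The two triangles form a convex quadrilateral inscribed in $R$. Replacing $e$ by $UV$ gives a narrower edge and two new boxed triangles.

As long as some edge has width greater than $\eta$, choose a widest edge $e$ and flip both $e$ and $\iota(e)$. If these edges are distinct, the flips do not interfere, since a triangle has no parallel sides. The triangulation stays invariant and boxed. Each new edge lies in an empty rectangle of width greater than $\eta$, so by (A) its height is bounded. Only finitely many saddle connections can therefore occur. The sum of the widths decreases at each step, so the process stops.

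The fold through $p$ was initially wider than $\eta$, so it has been flipped. The rectangle $R$ of its last flip is the bounding box of a parallelogram centered at $p$, and this gives (1). In the situation of (2), the fold is the widest edge of both adjacent triangles. The rectangle $R$ constructed from it has the required properties.
\end{proof}

We next show that $g_p$ is usually comparable to $\eta$. Let $X_u$ be the image of $X$ under the shear $(x,y)\mapsto(x-uy,y)$. For $p\in W$, let $E_p(\alpha,b)$ be the set of $u\in[-1,1]$ with the following property: $X_u$ has an empty rectangle of width $b$ centered at $p$, whose top side contains a singular point within $\alpha/2$ of its midpoint. This is a Borel set.

\begin{lemma}[Isolated segments are rare]
\label{lem:isolated}
Suppose $X$ has no horizontal saddle connection, $b\leq s$, and $0<\alpha\leq b/4$. Then $E_p(\alpha,b)$ has measure at most $16\alpha/b$.
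\end{lemma}

\begin{proof}
For $u\in E_p(\alpha,b)$, call the segment $\sigma$ from $p$ to the singular point in the definition a {\em witness} for $u$. Let $(x,y)$ be its holonomy in $X$, so that $y>0$ and $|x-uy|\leq\alpha/2$. Since $\sigma$ contains a link or spoke, $s\leq |x|+y\leq\alpha/2+2y$. Hence $y\geq b/4$. Define
$$J_\sigma=\{v:|x-vy|\leq\alpha/2\}\quad\text{and}\quad I_\sigma=\{v:|x-vy|\leq b/8\}.$$
Then $u\in J_\sigma\subset I_\sigma$. The interval $I_\sigma$ has length $b/(4y)\leq1$, so it lies in $[-2,2]$.

We claim that distinct witnesses have disjoint intervals $I_\sigma$. Let $\sigma$ be a witness for $u$, and let $\sigma'$ be another witness, with holonomy $(x',y')$ and $y'\leq y$. If $v\in I_\sigma\cap I_{\sigma'}$, then
$$|x'-uy'|\leq|x'-vy'|+|u-v|\,y'\leq b/8+b/4<b/2.$$
So in $X_u$ the segment $\sigma'$ lies in the empty rectangle associated to $\sigma$. If $y'<y$, its singular endpoint is in the interior, which is impossible. If $y'=y$, the top side contains two singular points, and hence a horizontal saddle connection. This is also impossible.

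The measure of $E_p(\alpha,b)$ is therefore at most
$\sum_\sigma|J_\sigma|=(4\alpha/b)\sum_\sigma|I_\sigma|\leq16\alpha/b.$
\end{proof}

\section{Finding links}
\label{sect:links}

Consider two parallelograms in the plane on opposite sides of a common side $e$. Put the origin at the midpoint of $e$, and regard $e$ as a vector. Let $f$ and $f'$ be the other side vectors, directed away from $e$. The centers of the parallelograms are $f/2$ and $f'/2$.

\begin{proposition}[Visibility]
\label{prop:visible}
If $e$ is strictly wider than both $f$ and $f'$, then the segment joining the centers crosses the interior of $e$. It therefore lies in the union of the parallelograms and avoids their vertices.
\end{proposition}
\begin{proof}
The segment meets the line containing $e$ at a convex combination of $f/2$ and $f'/2$. The first coordinate of this point is smaller in absolute value than half the width of $e$. So the point is in the interior of $e$. The last statement follows from convexity of each parallelogram.
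\end{proof}

\begin{remark}
In Hooper's family with $c\neq1$, the vectors from the center of the conic to consecutive vertices satisfy $f+f'=2c\,e$. Under this relation, the segment above meets the line containing $e$ at $c\,e/2$. So the centers see each other exactly when $|c|<1$. For $c\geq1$, the widths of a solution of this recurrence have no strict local maximum. Proposition \ref{prop:visible} says that the same is true along any chain in which consecutive centers fail to see each other.
\end{remark}

In a narrow triangulation the widths are bounded, so they cannot keep increasing for long. The next lemma makes this quantitative.

\begin{lemma}[The width inequality]
\label{lem:tree}
Let $X$ be generic, and let $\sT$ be an $\iota$-invariant triangulation whose edges have width at most $\eta$. Then there is a collection of at least
$$\frac1{6\eta}\sum_{p\in W}g_p$$
links, no two of which share an endpoint. Each has width at most $\eta$. If one of them joins $p$ to $q$, its height is at most the larger of the heights of $\Pi_p$ and $\Pi_q$.
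\end{lemma}

\begin{proof}
Form a graph whose vertices are the $\iota$-orbits of triangles, and whose edges are the $\iota$-orbits of edges of $\sT$ other than folds. It is connected. It has $n-2\geq 2$ vertices and $\big(3(n-2)-n\big)/2=n-3$ edges, so it is a tree. A triangle with $i$ folds gives a vertex of degree $3-i$. Let $t$ be the number of leaves. Then there are $t-2$ vertices of degree three. Cutting at all vertices of degree other than two divides the tree into $2t-3$ paths.

A leaf is a triangle with two folds, and the segment joining their midpoints is a link. The $2t$ points of $W$ which occur in this way each satisfy $g_p\leq\eta$.

Now consider one of the paths. Let its edges $e_0,\dots,e_r$ have widths $w_0,\dots,w_r\in(0,\eta]$. The vertex between $e_{i-1}$ and $e_i$ has one fold, with midpoint $p_i$. By \eqref{eq:gap}, $g_{p_i}=|w_i-w_{i-1}|$, and this is non-zero by genericity. Call $e_i$ a {\em peak} if $0<i<r$ and $w_i>\max(w_{i-1},w_{i+1})$. If there are $j$ peaks, then the sequence of widths splits into at most $2j+2$ monotone pieces. Hence
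$$\sum_{i=1}^r g_{p_i}\leq(2j+2)\eta.$$
At a peak $e_i$, Proposition \ref{prop:visible} applies to $\Pi_{p_i}$ and $\Pi_{p_{i+1}}$, developed along $e_i$. It gives a segment from $p_i$ to $p_{i+1}$. This is a link, since $e_i$ is not a fold and each parallelogram contains only its center from $W$ in its interior.

Let $J$ be the total number of peaks. Summing over the paths and leaves gives
$$\sum_{p\in W} g_p\leq2\eta(J+2t-3)+2t\eta\leq6\eta(J+t).$$
We have found $J+t$ links. They have no common endpoints, because consecutive edges cannot both be peaks. The holonomy of each is either half a side of a triangle, or $(f'-f)/2$ in the notation of Proposition \ref{prop:visible}. This gives the bounds on width and height.
\end{proof}

\section{Counting links and spokes}
\label{sect:counting}

It remains to control the heights of the links and to integrate over the shear parameter.

\begin{proof}[Proof of statement (1) of Theorem \ref{thm:uniform}]
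Rotate $X$ so that it has no horizontal saddle connection. Then $X_u$ is generic for all but countably many $u$. Set
$$\epsilon=2^{-21},\qquad \eta=\frac{16a}{\epsilon^2T},\qquad h=\frac a{\epsilon\eta},\qquad H=\frac{4a}{\epsilon^2\eta}=\frac T4.$$
The assumption on $T$ says that $\eta\leq s/2$. Say that $p\in W$ is {\em served} at $u$ if a link starting at $p$ has width at most $\eta$ and height at most $H$ in $X_u$. Let $z(u)$ be the number of served points. We will prove that
\begin{equation}
\label{eq:served}
\int_{-1}^1z(u)\,du\geq2^{-17}n.
\end{equation}

For each $p$, let $G_p$ be the complement in $[-1,1]$ of
$$E_p(2^{-6}\eta,\eta)\cup E_p(2^{-12}\eta,2^{-6}\eta).$$
By Lemma \ref{lem:isolated}, $G_p$ has measure at least one. Fix $u$ with $X_u$ generic, and triangulate $X_u$ by Lemma \ref{lem:narrow}. If $u\in G_p$, then statement (1) of that lemma shows that $\sigma_p$ has width greater than $2^{-6}\eta$. If $\sigma_p$ is the wider diagonal, statement (2) then shows that the other diagonal has width greater than $2^{-12}\eta$. In either case $g_p>2^{-12}\eta$. So Lemma \ref{lem:tree} provides at least
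$$m(u):=2^{-15}\,\#\{p:u\in G_p\}$$
links without common endpoints.

Call $p$ {\em bad} if one of the following holds:
\begin{enumerate}
\item[(i)] $u\in E_p(\epsilon\eta,\eta)$;
\item[(ii)] $\Area(\Pi_p)>a/\epsilon$;
\item[(iii)] $\sigma_p$ has height greater than $h$.
\end{enumerate}
Suppose $p$ is not bad. Let $(x,y)$ be the holonomy of $\sigma_p$, and let $(x',y')$ be that of the other diagonal. Then $|x|>\epsilon\eta$, $|y|\leq h$ and $|x'|\leq2\eta$. Since $|xy'-yx'|=2\Area(\Pi_p)$, we have
$$|xy'|\leq 2a/\epsilon+2\eta h=4a/\epsilon.$$
So $|y'|\leq H$, and $\Pi_p$ has height at most $H$. Therefore each of our links with no bad endpoint starts at a served point. This gives
\begin{equation}
\label{eq:bad}
z(u)\geq m(u)-\#\{\text{bad points}\}.
\end{equation}

Let $m'(u)$ be the number of points satisfying (i). Each triangle has at most two folds, so the areas of the $\Pi_p$ add up to at most $2\Area(X)$. Hence at most $2\epsilon n$ points satisfy (ii).

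Now consider the points $p$ which satisfy (iii) and are not served. Let $R\subset\R^2$ be the open rectangle of width $\eta$ and height $h$ centered at the origin. By Lemma \ref{lem:narrow}, there is an empty rectangle $F_p:R\to X_u$ with $F_p(0)=p$. We claim that the restrictions of these maps to $\frac12R$ are injective and have disjoint images.

Otherwise, $F_p(v)=F_q(v')$ for some $v,v'\in\frac12R$ with $(p,v)\neq(q,v')$. Moving both points along the vector $-v'$ gives $F_p(v-v')=q$, and so $v\neq v'$. The segment from $p$ with holonomy $v-v'\in R$ then begins with a link of width less than $\eta$ and height less than $h\leq H$. So $p$ is served, which is a contradiction.

Since $\frac12R$ has area $a/(4\epsilon)$, there are at most $4\epsilon n$ such points. So at most $4\epsilon n+z(u)$ points satisfy (iii), and \eqref{eq:bad} yields
$$2z(u)\geq m(u)-m'(u)-6\epsilon n.$$
We have $\int m\geq2^{-15}n$, and Lemma \ref{lem:isolated} gives $\int m'\leq16\epsilon n$. Thus $2\int z\geq(2^{-15}-28\epsilon)n\geq2^{-16}n$, which is \eqref{eq:served}.

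Finally, let $\gamma$ be a link with holonomy $(x,y)$ in $X$ which serves its starting point at some $u\in[-1,1]$. Then $\ell(\gamma)\leq|x|+|y|\leq\eta+2|y|$. Since $\ell(\gamma)\geq s\geq2\eta$, we get $\ell(\gamma)\leq4|y|\leq T$. The set of $u$ for which $|x-uy|\leq\eta$ has measure $2\eta/|y|\leq8\eta/\ell(\gamma)$. So \eqref{eq:served} implies
$$\sum_{\ell(\gamma)\leq T}\frac1{\ell(\gamma)}\geq\frac{2^{-17}n}{8\eta}=2^{-66}\,\frac{nT}a.\qedhere$$
\end{proof}

The sum we have just estimated could be dominated by links much shorter than $T$. This does no harm when we count spokes, because a shorter link produces proportionally more of them.

\begin{proof}[Proof of statement (2) of Theorem \ref{thm:uniform}]
Let $\gamma$ be a link starting at $p$, with length $\ell\leq T/8$. The closed geodesic $\gamma\cup\iota(\gamma)$ has length $2\ell$ and is the central curve of a maximal cylinder $C$. Let $w$ be the distance in $C$ from this curve to the boundary, so that $w\leq D$. The involution exchanges the two halves of $C$, so all points of $W\cap C$ lie on the central curve.

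Choose oriented Euclidean coordinates in which $\gamma$ points horizontally to the right. The upper boundary of $C$ contains a singular point. Hence for some $\tau\in\R$ and every $j\in\Z$, there is a spoke in $C$ which starts at $p$ and has holonomy $(\tau+2j\ell,w)$. Assign to $\gamma$ those spokes for which $T/4<\tau+2j\ell\leq T/2$. There are at least $\lfloor T/(8\ell)\rfloor\geq T/(16\ell)$ of them, and their lengths lie in $(T/4,T]$.

We claim that no spoke $\delta$ is assigned to two different links $\gamma$ and $\gamma'$. Both links would start at the initial point $p$ of $\delta$. Let $\phi$ and $\phi'$ be the counterclockwise angles from them to $\delta$. These lie in $(0,\pi/2)$, and we may assume that $\phi'<\phi$. The closed geodesic through $\gamma'$ then leaves $p$ into the upper half of $C$, at the angle $\phi-\phi'$. It climbs more slowly than $\delta$, and its length is at most $T/4<\ell(\delta)$. So it never reaches the boundary of $C$, and its distance from the central curve is strictly increasing. It cannot return to $p$, which is a contradiction.

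By statement (1), the number of spokes of length at most $T$ is therefore at least
$$\frac T{16}\sum_{\ell(\gamma)\leq T/8}\frac1{\ell(\gamma)}\geq2^{-73}\,\frac{nT^2}a.\qedhere$$
\end{proof}

\section{Passing to the limit}
\label{sect:limit}

Because the constants in Theorem \ref{thm:uniform} do not depend on $n$, we can apply it to $X_K$ and let $K$ tend to infinity.

\begin{proposition}[Counting on a folded sphere]
\label{prop:sphere}
Let $Y$ be a folded sphere with $k$ poles. For all sufficiently large $T$, the sum of $1/\ell(\gamma)$ over the links of $Y$ of length at most $T$ is at least $2^{-68}k^2T/\Area(Y)$. The number of spokes of length at most $T$ is at least $2^{-75}k^2T^2/\Area(Y)$.
\end{proposition}

\begin{proof}
On $X_K$ we have
$$a\leq\frac{2\Area(Y)}k\quad\text{and}\quad\frac na\geq\frac{k^2K}{2\Area(Y)}.$$
The number $s$ is at least the smallest altitude of a triangle from Proposition \ref{prop:shapes}. The number $D$ is at most the diameter of the cut disk. So there is a $T_0$, independent of $K$, such that Theorem \ref{thm:uniform} applies to every $X_K$ for $T\geq T_0$. Fix such a $T$.

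Use the triangulation of Proposition \ref{prop:shapes}. A sufficiently short segment crosses only consecutive edges about one vertex. It turns through an angle less than $\pi$ as seen from this vertex, so it crosses a bounded number of edges. Hence a link or spoke of length at most $T$ crosses at most $M$ edges, where $M$ depends only on $Y$ and $T$. Such a segment is determined by the triangles it passes through, so each point of $W$ starts a bounded number of them.

Call a link or spoke {\em exceptional} if it meets a lift of one of the two folded free sides at a point outside $\Sigma$. These lifts consist of four edges. An exceptional segment of length at most $T$ starts within a bounded number of triangles of one of them. So the number of such segments is bounded independently of $K$, and so is the sum of their reciprocal lengths.

Every other link or spoke of $X_K$ projects to a link or spoke of $Y$ of the same length. Each of the latter has at most $2K$ such lifts, since there are $K$ choices of starting point and two choices of direction. Divide the estimates of Theorem \ref{thm:uniform} by $2K$ and let $K\to\infty$.
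\end{proof}

For the rest of the paper, $P$ is admissible and $Y$ is the folded sphere associated to it in section \ref{sect:surfaces}. Note that $\Area(Y)\leq2\Area(P)$. Each billiard path in $P$ has at most two lifts to geodesics in $DP$.

\begin{proof}[Proof of Theorem \ref{thm:diagonals}]
Lift a spoke $\delta$ of $Y$ to $DP$. The lift ends at a vertex and has no vertex in its interior. If it starts at a vertex, it is a segment between vertices. Otherwise it starts at a fixed point of $\rho$, and together with its image under $\rho$ it forms a segment between vertices of length $2\ell(\delta)$. In either case, this segment determines $\delta$.

Apart from finitely many segments which are sides of $P$, these project to generalized diagonals. Each generalized diagonal arises from at most two spokes. The theorem now follows from Proposition \ref{prop:sphere}, applied with $T/2$.
\end{proof}

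\begin{proof}[Proof of Corollary \ref{cor:complexity}]
Let $N^{\mathit{comb}}_P(j)$ be the number of oriented generalized diagonals consisting of at most $j$ segments. For convex $P$, the main identity of \cite{CHT} states that
$$p_P(m)=\sum_{j=0}^{m-1}N^{\mathit{comb}}_P(j),$$
where the term $j=0$ counts the vertices. The argument about short segments in the proof of Proposition \ref{prop:sphere} shows that a billiard path of length at most $T$ has $O(T+1)$ reflections. By Theorem \ref{thm:diagonals}, $N^{\mathit{comb}}_P(j)$ is then at least a positive multiple of $j^2$ for large $j$. Summing gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bands}]
Let $\gamma$ be a link of $Y$. A geodesic which is parallel and sufficiently close to $\gamma$ turns around the pole at each end, and closes up after length $2\ell(\gamma)$. Its lift to $DP$ closes up after length at most $4\ell(\gamma)$. So $\gamma$ gives a band of length at most $4\ell(\gamma)$.

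We bound the number of links which give the same band. A band has at most two lifts to $DP$, and each develops to a maximal open strip $S$ free of vertices. The link is the image of a line in the closure of $S$ which passes through a preimage of a pole. If this line lies in $S$, then the preimage is a fixed point of $\rho$. Since $\rho$ permutes the vertices, the half-turn about this point preserves $S$, so the line is the central line of $S$.

Thus there are at most three such lines in each strip, and each gives at most two oriented links. A band therefore arises from at most twelve links, and
$$\sum_{\ell(\mathcal B)\leq T}\frac1{\ell(\mathcal B)}\geq\frac1{48}\sum_{\ell(\gamma)\leq T/4}\frac1{\ell(\gamma)}.$$
Proposition \ref{prop:sphere} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bands}]
Statement (1) holds because $\lfloor T/\ell\rfloor\geq T/(2\ell)$ whenever $\ell\leq T$.

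For (2), put $\kappa'=\kappa/\Area(P)$ and $f_j=f_P(2^j)$. The bands with length in $(2^{j-1},2^j]$ contribute at most $2^{1-j}f_j$ to the sum in Theorem \ref{thm:bands}. Those of length at most one contribute a constant. So there is a $J_0$ such that
$$\sum_{j=1}^J2^{-j}f_j\geq\frac{\kappa'}4\,2^J\qquad\text{for all }J\geq J_0.$$
Since $\sum_{i\geq0}2^{-i/3}<5$, some $j\in\{1,\dots,J\}$ satisfies $2^{-j}f_j\geq(\kappa'/20)\,2^{J-(J-j)/3}$. Equivalently,
$$f_j\geq\frac{\kappa'}{20}\,4^{\,j+(J-j)/3}.$$
As $f_P$ is non-decreasing, we get $f_i\geq\kappa'4^i/20$ whenever $j\leq i\leq j+(J-j)/3$. These values of $i$ make up at least a third of the integers in $[j,J]$.

Repeat the argument with $j-1$ in place of $J$, and continue until the upper limit falls below $J_0$. At least $(J-J_0)/3$ of the integers in $[1,J]$ then satisfy the desired inequality.
\end{proof}

\end{document}
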